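\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsfonts, amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\def\reg{\operatorname{reg}}
\def\codim{\operatorname{codim}}
\def\Fitt{\operatorname{Fitt}}
\def\Hom{\operatorname{Hom}}
\def\Ext{\operatorname{Ext}}
\def\Der{\operatorname{Der}}
\def\DR{\operatorname{DR}}
\def\gr{\operatorname{gr}}
\def\sHom{{\mathcal H}om}
\def\sExt{{\mathcal E}xt}
\def\mm{{\mathfrak m}}
\def\ff{{\mathfrak f}}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\HH{{\mathbb H}}
\def\cA{{\mathcal A}}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cJ{{\mathcal J}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\cO{{\mathcal O}}
\def\cS{{\mathcal S}}
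\def\cT{{\mathcal T}}
\def\ee{{\mathbf e}}
\def\yy{{\mathbf y}}

\begin{document}
\title[Regularity of smooth varieties]{The Eisenbud--Goto bound for smooth varieties up to a cubic error term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper studies the regularity conjecture of Eisenbud and Goto for a smooth non-degenerate complex projective variety $X$. We prove that
$$\reg X \le \deg X - \codim X + 1 + 2(\dim X)^3.$$
In the classical bounds for arbitrary dimension, the degree is multiplied by the dimension or the codimension. Our error term is controlled by the intercept of the function $\reg J^t$, where $J$ is generated by $\dim X+2$ generic linear forms in the coordinate ring of $X$. The usual projection method cannot give a polynomial error term, because general projections can have fibers whose length is exponential in $\sqrt{\dim X}$. We get around these fibers by differentiating with respect to the center of the projection.
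\end{abstract}

\maketitle

\section*{Introduction}

Let $S = \CC[x_0,...,x_r]$ and let $\mm$ be its maximal graded ideal. The Castelnuovo-Mumford regularity of a finitely generated graded $S$-module $M$ is the number
$$\reg M := \max\{i+j|\ H_\mm^i(M)_j \neq 0\}.$$
For a projective variety $X \subset \PP^r$ with defining ideal $I$, one sets $\reg X := \reg I$. This number bounds the degrees of the equations of $X$ and controls those of all their syzygies.

Let $X$ be non-degenerate of dimension $n$, degree $d$ and codimension $c$. In 1984 Eisenbud and Goto \cite{EG} conjectured that
$$\reg X \le d-c+1.$$
McCullough and Peeva \cite{MP} showed that for singular varieties there is not even a bound which is polynomial in $d$. The smooth case, which goes back to Castelnuovo, is still open. It was settled for curves by Gruson, Lazarsfeld and Peskine \cite{GLP} and for surfaces by Pinkham \cite{Pi} and Lazarsfeld \cite{La1}. For $n = 3,4,5,6$, Kwak \cite{Kw1,Kw2} obtained the conjectured bound up to the error term $\binom n3$. For $n \le 14$, Chiantini, Chiarli and Greco \cite{CCG} obtained an error term depending on $n$ and $r$.

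The classical bounds for smooth varieties of arbitrary dimension have the wrong leading coefficient. Mumford \cite{BM} proved $\reg X \le (n+1)(d-2)+2$, Bertram, Ein and Lazarsfeld \cite{BEL} proved $\reg X \le c(d-1)+1$, and Kwak and Park \cite{KP} proved $\reg X \le n(d-2)+1$ for $c \ge 2$.

This problem is one of the sources of the study of regularity functions of powers. The work \cite{BEL} led to the theorem that $\reg J^t$ is asymptotically linear for every graded ideal $J$ \cite{CHT,Ko,TW}. Hoa, Nguyen and Trung \cite{HNT} showed that in an arbitrary graded algebra there are few constraints on such functions. In the coordinate ring of a smooth variety they carry geometric information: if $J$ is generated by $n+2$ generic linear forms, then
$$\reg J^t = t + \varepsilon \ \text{ for } t \gg 0,$$
where $\varepsilon+1$ is the maximal regularity of the fibers of the generic projection $\pi: X \to \PP^{n+1}$. This is due to Eisenbud and Harris \cite{EH}. Beheshti and Eisenbud \cite{BE} conjectured that $\varepsilon \le n$. They observed that this would give the Eisenbud-Goto bound up to the error term $\sum_{i=3}^{n+1}(i-2)\binom{c-2+i}{i}$, which is exponential in $n$ for $r = 2n+1$.

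There is an intrinsic obstacle to a polynomial error term in this approach. The method of Lazarsfeld needs a surjection $\oplus_i \cO(-a_i) \to \pi_*\cO_X$, and each summand with $a_i \ge 3$ contributes to the error. On the other hand, $\pi$ may have fibers of length about $2^{\sqrt n}$ \cite[Section 2]{BE} (see also \cite{Ra}). For such varieties in $\PP^{2n+1}$, the number of these summands grows faster than any polynomial in $n$.

{\it Throughout this paper $X \subsetneq \PP^r$ is a smooth irreducible non-degenerate complex projective variety of dimension $n \ge 1$, degree $d$ and codimension $c$, and $R = S/I$ is its coordinate ring.}

Our main result shows that the lengths of the fibers play no role, and that only the intercept $\varepsilon$ matters.
\medskip

\noindent {\bf Theorem \ref{main1}}.
{\it $\reg X \le d-c+1 + (2n^2+4n+1)\max\{\varepsilon-2,0\}$.}
\medskip

We include a short proof of the inequality $\varepsilon \le n$ in Proposition \ref{intercept}. So we obtain, in every dimension, an error term of the same order as the one of Kwak for $n \le 6$.
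\medskip

\noindent {\bf Theorem \ref{main2}}.
{\it $\reg X \le d-c+1+2n^3$.}
\medskip

Consequently, $I$ is generated in degree at most $d-c+1+2n^3$, and $\reg X \le d$ if $c > 2n^3$. We do not prove the conjecture itself, and for $3 \le n \le 6$ the bounds of Kwak are better than ours.

Our idea is to let the projection move. We filter $\cO_{\PP^{n+1}}$ by the multiplier ideals $\cJ_0 \subseteq \cJ_1 \subseteq \cdots$ of certain Fitting ideals attached to $\pi$. This filtration can be about as long as the longest fiber. We first show that Lazarsfeld's argument can be truncated: the sections of $\cO_X(k)$ which come from $\cJ_b$ are polynomials, at a cost which is linear in $b$.

Now suppose that a linear functional on $H^0(X,\cO_X(k))$ vanishes on the polynomials. It does not depend on $\pi$, whereas $\cJ_b$ does. By differentiating $n$ times with respect to $\pi$, and using only $O(n^2)$ steps of the filtration, we show that the functional becomes zero in a de Rham cohomology group of the space of projections. Finally, we prove that the functionals embed into this group. This step rests on a transversality property of generic projections and on Saito's Hodge filtration.

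The four sections of the paper treat the intercept $\varepsilon$, the ideals $\cJ_b$, the embedding into de Rham cohomology, and the regularity of $X$. We refer to \cite[Chapter 9]{La2} for multiplier ideals.

\section{The function $\reg J^t$}

Let $K = \CC(u_{ij})$, where the $u_{ij}$, $0 \le i \le n+1$, $0 \le j \le r$, are indeterminates. Set $\ell_i = \sum_j u_{ij}x_j$ and $J = (\ell_0,...,\ell_{n+1}) \subset R \otimes K$. These forms define a finite morphism
$$\pi: X_K \to P := \PP^{n+1}_K.$$
Set $\cA = \pi_*\cO_{X_K}$, and let $\varepsilon$ be the intercept of the function $\reg J^t$.

\begin{Lemma} \label{EH} {\rm \cite[Theorems 0.1 and 2.1]{EH}}
The forms of degree $a$ in $x_0,...,x_r$ generate the sheaf $\cA(a)$ if and only if $a \ge \varepsilon$.
\end{Lemma}

The derivations $\partial_{ij} = \partial/\partial u_{ij}$ act on $\cO_{X_K}$ and annihilate $\cO_X$. Let $A$ be the coordinate ring of the affine chart $\{\ell_0 \neq 0\}$ of $X_K$. It is generated over $K$ by the elements $z_j = x_j/\ell_0$. Set $y_i = \ell_i/\ell_0$ and $\yy = (y_1,...,y_{n+1}) \in A^{n+1}$. If $\ee_1,...,\ee_{n+1}$ denote the unit vectors, then
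\begin{equation} \label{derivative}
\partial_{ij}\yy = z_j\ee_i \ \text{ for } i \ge 1.
\end{equation}

The completion of a discrete valuation ring containing $K$ has the form $V = L[[s]]$ for a field $L \supseteq K$. We extend $\partial_{ij}$ to $L$ and let it act on the coefficients of the power series. This gives a derivation $\widetilde\partial_{ij}$ of $V$ which {\it maps every ideal of $V$ into itself}.

The next statement is the case of projections to $\PP^{n+1}$ in \cite[Conjecture 1.3]{BE}. The observation that the constant vectors must span a submodule goes back to Mather \cite{Ma} and to Beheshti and Eisenbud \cite[Section 3]{BE}. We apply it along valuations.

\begin{Proposition} \label{intercept}
$\varepsilon \le n$.
\end{Proposition}

\begin{proof}
In this proof we replace $K$ by its algebraic closure, to which the $\partial_{ij}$ extend. By symmetry it suffices to consider a fiber of $\pi$ in the chart $\{\ell_0 \ne 0\}$. Its ideal $\mathfrak q \subset A$ is generated by the components of $\mathbf f = \yy - \mathbf b$ for some $\mathbf b \in K^{n+1}$. By Lemma \ref{EH} we have to show that $A/\mathfrak q$ is spanned by the polynomials of degree $\le n$ in the $z_j$.

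Fix a log resolution of $\mathfrak q$. Let $E$ be a prime divisor on it which lies over a point $p$ of the fiber, with valuation $v$ and discrepancy $k_E$. Let $\gamma: A \to V = L[[s]]$ be the map to the completed local ring of $E$. Set $m = v(\mathfrak q)$. Let $Q_E$ be the cokernel of the map
$$V \otimes_A \Der_K(A) \to (V/s^mV)^{n+1}, \quad \xi \mapsto \xi\mathbf f.$$
Let $M_E$ be the image of $A^{n+1}$ in $Q_E$ and $\lambda_E = \dim_K M_E$.

The vector fields tangent to $E$ span a submodule of colength $k_E+1$ in $V \otimes_A \Der_K(A)$, and they map $\mathbf f$ into $s^mV^{n+1}$. Hence the length of $Q_E$ is at least $(n+1)m-k_E-1 \ge nm-k_E$. Choose $x \in \mm_p$ with $v(x) = v(\mm_p)$. Since $M_E$ generates $Q_E$ over $V$, the $V/xV$-module $x^iQ_E/x^{i+1}Q_E$ is generated by $\dim_K x^iM_E/x^{i+1}M_E$ elements. Summing over $i$ we get
$$\lambda_E\, v(\mm_p) \ge nm-k_E.$$
For every $p$ choose $E = E(p)$ with maximal $\lambda_E$, and denote this maximum by $\lambda_p$. The above inequality and Skoda's theorem \cite[Theorem 9.6.21]{La2} show that, locally at $p$,
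$$\mm_p^{\lambda_p} \subseteq \cJ(\mathfrak q^n) \subseteq \mathfrak q.$$

The map $\widetilde\partial_{ij}\gamma - \gamma\partial_{ij}: A \to V$ is a $K$-derivation, and $\widetilde\partial_{ij}\gamma(\mathbf f) \in s^mV^{n+1}$. Therefore $\partial_{ij}\mathbf f$ vanishes in every $Q_E$. By \eqref{derivative},
$$\partial_{ij}\mathbf f = z_j\ee_i - \partial_{ij}\mathbf b \ \text{ for } i \ge 1.$$
Hence the image of $K^{n+1}$ in $\oplus_p Q_{E(p)}$ is stable under all $z_j$. So it equals the image of $A^{n+1}$, which is $\oplus_p M_{E(p)}$ by the Chinese remainder theorem. Thus $\sum_p \lambda_p \le n+1$.

Fix $p$. For every other point $q$ of the fiber choose a polynomial $h_q$ of degree one which vanishes at $q$ but not at $p$. The products of $\prod_{q \ne p} h_q^{\lambda_q}$ with the polynomials of degree $< \lambda_p$ span the local factor of $A/\mathfrak q$ at $p$. They have degree $\le n$.
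\end{proof}

\section{The ideals $\cJ_b$}

From now on we set $a = \max\{\varepsilon,2\}$. By Proposition \ref{intercept}, $a \le n+1$.

Choose $c-1$ linear forms which complete $\ell_0,...,\ell_{n+1}$ to a basis of $S_1 \otimes K$. Together with the constant 1 they define a map
$$B_0 := \cO_P \oplus \cO_P(-1)^{c-1} \to \cA.$$
Its cokernel $\cC$ is a torsion sheaf on $P$. For $b \ge 0$ we set
$$\ff_b := \Fitt_b \cC, \qquad \cJ_b := \cJ(\ff_b),$$
where $\cJ(\ff_b) \subseteq \cO_P$ is the multiplier ideal with exponent one.

We shall use the following elementary facts on Fitting ideals.

(F1) If $M'$ is the quotient of a module $M$ by $b$ elements, then $\Fitt_i M' \subseteq \Fitt_{i+b}M$. If these elements run through all $b$-tuples from a generating set of $M$, the ideals $\Fitt_0 M'$ generate $\Fitt_b M$.

(F2) If all ideals of minors of a matrix over a local domain are principal, the matrix is equivalent to a diagonal matrix whose entries are ordered by divisibility. Hence, on a log resolution $\mu: Y \to P$ of the ideals $\ff_b$, we have locally
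$$\mu^*\cC \cong \oplus_{i \ge 1} \cO_Y/(h_i), \qquad \ff_b\cO_Y = (h_{b+1}h_{b+2}\cdots),$$
where $h_{i+1}$ divides $h_i$ and $h_i = 1$ for $i \gg 0$.

(F3) If $\Fitt_0 M$ is a nonzero principal ideal of a local domain, then $M$ is presented by an injective square matrix. This follows from Cramer's rule.
\smallskip

The derivative of a minor lies in the ideal of the next smaller minors. Hence every derivation maps $\ff_b$ into $\ff_{b+1}$. The multiplier ideals inherit this property. The proof is modelled on Kiselman's attenuation of singularities \cite{Ki}.

\begin{Lemma} \label{stable}
Every local $\CC$-derivation $\xi$ of $\cO_P$ satisfies $\xi\cJ_b \subseteq \cJ_{b+1}$ for $b \ge 1$.
\end{Lemma}

\begin{proof}
After spreading out over an open subset of the space of the $u_{ij}$, we may assume that $\cC$ is a torsion sheaf and $\xi$ a vector field on a smooth complex variety $Z$. On $Z \times \mathbb A^1$, with coordinate $\tau$ on $\mathbb A^1$, consider the ideal $\mathfrak b = \sum_j \ff_j\tau^j$. It is stable under $\tau\xi$. Hence the local flow of $\tau\xi$ preserves $\mathfrak b$, and therefore also $\cJ(\mathfrak b)$. So $\cJ(\mathfrak b)$ is stable under $\tau\xi$.

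Let $h \in \cJ_b$. For a small rational number $\theta > 0$ we have
$$h\tau^{b-1} \in \cJ\big((\ff_b\tau^b)^{1-\theta}\cdot\ff_0^{\theta}\big) \subseteq \cJ(\mathfrak b).$$
Hence $\xi(h)\tau^b \in \cJ(\mathfrak b)$.

Let $E$ be a prime divisor on a log resolution $Y$ as in (F2), with valuation $v$ and discrepancy $k_E$. Set $w = v(h_{b+1})$. Let $\widetilde v$ be the monomial extension of $v$ to $Y \times \mathbb A^1$ with $\widetilde v(\tau) = w$. Its log discrepancy is $k_E+1+w$. Since the sequence $v(h_i)$ is weakly decreasing,
$$\widetilde v(\mathfrak b) = \min_j \{v(\ff_j)+jw\} = v(\ff_{b+1}) + (b+1)w.$$
The condition $\xi(h)\tau^b \in \cJ(\mathfrak b)$ implies $v(\xi h) + bw + k_E+1+w > \widetilde v(\mathfrak b)$. Thus $v(\xi h)+k_E \ge v(\ff_{b+1})$ for all $E$, which means $\xi h \in \cJ_{b+1}$.
\end{proof}

Now we recall the construction of Lazarsfeld \cite{La1}, but without any assumption of surjectivity. By Lemma \ref{EH} there is an exact sequence
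$$0 \to E_1 \to E_0 := B_0 \oplus (S_a \otimes \cO_P(-a)) \to \cA \to 0.$$
The sheaf $\cA$ is Cohen-Macaulay of codimension one and degree $d$. Hence $E_1$ is locally free of the same rank as $E_0$, and $\det E_1 = (\det E_0)(-d)$.

Any $b$ forms of degree $a$ with coefficients in $K$ define a map
$$B := B_0 \oplus \cO_P(-a)^b \to E_0.$$
Define $G_B$ by the exact sequence
$$0 \to E_0^* \to E_1^* \oplus B^* \to G_B \to 0.$$
It has rank $\rho = c+b$, and $\det G_B = \cO_P(d+c-1+ab)$. Its derived dual is the complex
$$G_B^\vee = [E_1 \oplus B \to E_0] \simeq [B \to \cA]$$
in degrees 0 and 1. Thus $\cC_B := \sExt^1(G_B,\cO_P)$ is the quotient of $\cC$ by the given $b$ forms. The maximal minors of the presentation of $G_B$ define a surjection
\begin{equation} \label{minors}
\textstyle \bigwedge^\rho G_B \to (\Fitt_0\cC_B) \otimes \det G_B.
\end{equation}

\begin{Lemma} \label{regular}
The sheaf $G_B$ is $(-2)$-regular.
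\end{Lemma}

\begin{proof}
By Serre duality we have to show that $\HH^q(P,G_B^\vee(1-q)) = 0$ for $0 \le q \le n$. For $q = 0$ this group is the kernel of $S_1 \otimes K \to H^0(\cA(1))$, which vanishes because $X$ is non-degenerate. For $q = 1$ it is the cokernel of $H^0(B) \to H^0(\cA) = K$. For $2 \le q \le n$ it equals $H^{q-1}(X_K,\cO(1-q))$, which is zero by the Kodaira vanishing theorem.
\end{proof}

\begin{Lemma} \label{Nadel}
$H^p(P,\cJ_b(k-a)) = 0$ for $p \ge 1$ and $k \ge d-c+(a-2)b$.
\end{Lemma}

\begin{proof}
By Lemma \ref{regular}, $G_B(-2)$ is globally generated. By \eqref{minors} and (F1), so is $\ff_b(m)$ for
$$m = d+c-1+ab-2\rho = d-c-1+(a-2)b.$$
The Nadel vanishing theorem gives $H^p(P,\cJ_b(j)) = 0$ for $p \ge 1$ and $j \ge m-n-1$. Since $a \le n+1$, this applies to $j = k-a$.
\end{proof}

If $G_B$ is locally free, then $G_B^\vee \cong \bigwedge^{\rho-1}G_B \otimes (\det G_B)^{-1}$, and Lemma \ref{regular} bounds the regularity of $G_B^\vee$. This is Lazarsfeld's argument. The following substitute needs only $b+2n+1$ forms, however long the fibers of $\pi$ are.

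\begin{Proposition} \label{factor}
Let $b \ge 0$ and $b' = b+2n+1$. There are $b'$ forms of degree $a$ such that, for $B = B_0 \oplus \cO_P(-a)^{b'}$ and $\rho = c+b'$, the natural map
$$\cJ_b \otimes G_B^\vee \to \cJ_{b'} \otimes G_B^\vee$$
factors in the derived category through
$$\cE := \underbrace{G_B \otimes^L \cdots \otimes^L G_B}_{\rho-1} \otimes\, (\det G_B)^{-1}.$$
\end{Proposition}

\begin{proof}
We use twice the following consequence of a dimension count. Suppose that a coherent sheaf is locally generated by $q$ elements and that its support has dimension $\le m$. Then it is generated by $q+m$ general members of any finite-dimensional generating space of sections.

Let $\mu: Y \to P$ be a log resolution of the ideals $\ff_j$. Set $\cL_j = \ff_j\cO_Y$ and $H = \mu^*G_{B_0}$. The presentation of $G_{B_0}$ is the transpose of a presentation of $\cC$. By (F2), $Y$ is covered by finitely many open sets on which
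$$H \cong \cO_Y^c \oplus \bigoplus_{i \ge 1}\cO_Y/(h_i).$$

We first construct a large subsheaf of $H$ with few generators. Choose a line bundle $N$ such that $H \otimes N$ is globally generated. Let
$$\sigma: (N^{-1})^{c+b+n+1} \to H$$
be a general map, with image $H'$ and cokernel $\cT$. On each of the above open sets, $H'$ maps onto $\cO_Y^c \oplus \bigoplus_{i \le b}\cO_Y/(h_i)$. Hence $\cT$ is locally a quotient of $\bigoplus_{i>b}\cO_Y/(h_i)$, so that
$$\cL_b \subseteq \cL := \Fitt_0\cT.$$
Cokernels and Fitting ideals commute with pullback. Replacing $Y$ by a higher log resolution and $\sigma$ by its pullback, we may assume that $\cL$ is invertible.

By (F3), $\cT$ is locally presented by a square matrix. By (F1), the entries of the adjugate matrix lie in
$$\Fitt_1\cT \subseteq \Fitt_{c+b+n+2}H = \cL_{b+n+2} \subseteq \cL_{b'}.$$
Dividing the adjugate matrix by a generator of $\cL_{b'}$, we see that
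\begin{equation} \label{annihilate}
(\cL\cL_{b'}^{-1})\,\cT = 0.
\end{equation}

Next we choose the forms. Since $H$ and $\cT$ have local projective dimension $\le 1$, so does $H'$. Hence $\ker\sigma$ is locally free of rank $b+n+1$. The torsion sheaf $\cS = \sExt^1(H',\cO_Y)$ is a quotient of $(\ker\sigma)^*$. It is also a quotient of $\sExt^1(H,\cO_Y) = \mu^*\cC$, because $\sExt^2(\cT,\cO_Y) = 0$. Therefore $b'$ general forms of degree $a$ define a surjection $\mu^*\cO_P(-a)^{b'} \to \cS$. Let $B$ be defined by these forms.

Set $G = \mu^*G_B$. There is an exact sequence
$$0 \to \mu^*\cO_P(a)^{b'} \to G \to H \to 0.$$
Let $G' \subseteq G$ be the preimage of $H'$. It has local projective dimension $\le 1$, and $\sExt^1(G',\cO_Y)$ is the cokernel of $\mu^*\cO_P(-a)^{b'} \to \cS$, which is zero. Hence $G'$ is locally free of rank $\rho$. Since $G/G' = \cT$, we have $\det G' = \cL \otimes \det G$.

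By \eqref{annihilate}, the multiplication map $\cL\cL_{b'}^{-1} \otimes G \to G$ factors through $G'$. Apply $R\sHom(-,\cL)$ and use $\cL_b \subseteq \cL$. We find that the natural map $\cL_b \otimes G^\vee \to \cL_{b'} \otimes G^\vee$ factors through a map
$$\beta: \cL \otimes G'^* \to \cL_{b'} \otimes G^\vee.$$
A map between these two objects of the derived category is the same as a map of sheaves $\cL \otimes G'^* \otimes G \to \cL_{b'}$. So it is determined at the generic point of $Y$, where $\beta$ is the evaluation pairing.

On the other hand, consider the composition
\begin{align*}
\cL \otimes G'^* \cong {\textstyle\bigwedge^{\rho-1}}G' \otimes (\det G)^{-1} & \to L\mu^*\cE \to {\textstyle\bigwedge^{\rho-1}}G \otimes (\det G)^{-1}\\
& \to \sHom(G,\cL_{b'}) \to \cL_{b'} \otimes G^\vee.
\end{align*}
The first arrow comes from the splitting $\bigwedge^{\rho-1}G' \to G'^{\otimes(\rho-1)}$ and the inclusion $G' \subseteq G$. The second is the projection to the ordinary tensor power, followed by the exterior product. The third is given by \eqref{minors}, since $\Fitt_0\cC_B \subseteq \ff_{b'}$. At the generic point this composition is again the evaluation pairing. Hence it equals $\beta$.

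Thus $\cL_b \otimes G^\vee \to \cL_{b'} \otimes G^\vee$ factors through $L\mu^*\cE$. Now tensor with $\omega_{Y/P}$ and apply $R\mu_*$. By local vanishing, $R\mu_*(\omega_{Y/P} \otimes \cL_j) = \cJ_j$ and $R\mu_*\omega_{Y/P} = \cO_P$. The assertion follows from the projection formula.
\end{proof}

Set $\cF_b = \pi^*\cJ_b$. These sheaves may have torsion. They come with natural maps $\cF_b \to \cF_{b+1} \to \cO_{X_K}$.

\begin{Theorem} \label{truncated}
Let $b \ge 0$, $b' = b+2n+1$ and $k \ge d-c+(a-2)b'$. \par
{\rm (1)} The image of $H^0(\cF_b(k)) \to H^0(\cO_{X_K}(k))$ is contained in $R_k \otimes K$. \par
{\rm (2)} The map $H^p(\cF_b(k)) \to H^p(\cF_{b'}(k))$ is zero for all $p \ge 1$.
\end{Theorem}

\begin{proof}
Let $B$ and $\cE$ be as in Proposition \ref{factor}. By Lemma \ref{regular}, $G_B$ has a resolution whose $j$-th term is a sum of copies of $\cO_P(2-j)$. Hence $\cE$ is represented by a complex whose term in degree $-j$, $j \ge 0$, is a sum of copies of $\cO_P(-m-j)$, where
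$$m = d+c-1+ab'-2(\rho-1) = d-c+1+(a-2)b'.$$
Since $k \ge m-1$, this implies $\HH^{p+1}(\cE(k)) = 0$ for all $p \ge 0$.

The map $\cJ_j \otimes E_1 \to \cJ_j \otimes E_0$ is injective, and its cokernel is $\cJ_j \otimes \cA = \pi_*\cF_j$. So we have exact sequences
$$H^p(\cJ_j \otimes B(k)) \to H^p(\cF_j(k)) \to \HH^{p+1}(\cJ_j \otimes G_B^\vee(k)).$$
Compare them for $j = b$ and $j = b'$. By Proposition \ref{factor}, the map between the right-hand terms is zero. Therefore the image of $H^p(\cF_b(k))$ in $H^p(\cF_{b'}(k))$ comes from $H^p(\cJ_{b'} \otimes B(k))$. For $p = 0$ this proves (1), because the sections of $B(k)$ map to forms of degree $k$. For $p \ge 1$ this group vanishes by Lemma \ref{Nadel}.
\end{proof}

\section{The divisor $D$}

The forms $\ell_0,...,\ell_n$ define a finite flat morphism $\nu: X_K \to \PP^n_K$ of degree $d$. Let $f \in K[Y_0,...,Y_{n+1}]$ be the characteristic polynomial of the multiplication by $\ell_{n+1}$ on $\nu_*\cO_{X_K}$. It is a form of degree $d$ which is monic in $Y_{n+1}$. Set
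$$g = \frac{\partial f}{\partial Y_{n+1}}(\ell_0,...,\ell_{n+1}) \in H^0(X_K,\cO(d-1)).$$
Then $g \ne 0$, because $\ell_{n+1}$ separates the points of the generic fiber of $\nu$. Let $D$ be the zero set of $g$ and $U = X_K \setminus D$.

At a point of $U$, the value of $\ell_{n+1}$ is a simple root of the characteristic polynomial. So the fiber of $\pi$ through this point has length one, and $\cC$ vanishes at its image. Therefore,
\begin{equation} \label{trivial}
\cF_b|_U = \cO_U \ \text{ for all } b \ge 0.
\end{equation}

The divisor $D$ can be extremely singular. Nevertheless, up to integral closure, the effect on $g$ of moving a point of $X$ can be reproduced by moving the projection. We state this on the chart $\{\ell_0 \ne 0\}$, where we write $g$ for $g/\ell_0^{d-1} \in A$. By symmetry, the analogous statement holds on the charts $\{\ell_i \ne 0\}$, $i \le n$, which cover $X_K$.

\begin{Proposition} \label{transversal}
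For every $\xi \in \Der_K(A)$, the element $\xi g$ is integral over the ideal generated by $g$ and the elements $\partial_{ij}g$, $i \ge 1$.
\end{Proposition}

\begin{proof}
We use the valuative criterion. Let $\gamma: A \to V = L[[s]]$ be an injective homomorphism with $K \subseteq L$. After enlarging $L$ and adjoining a root of $s$, the restriction of $\gamma$ to $K[y_1,...,y_n]$ has $d$ distinct extensions $\gamma_1 = \gamma, \gamma_2,...,\gamma_d: A \to V$. They are injective, so they extend to the field of fractions. For $l \ge 2$ set $\tau_l = \gamma(y_{n+1}) - \gamma_l(y_{n+1})$. Then
$$\gamma_l(\yy) = \gamma(\yy) - \tau_l\ee_{n+1}, \qquad \gamma(g) = \tau_2\cdots\tau_d.$$

Consider the vector $\eta = (-\partial y_{n+1}/\partial y_1,...,-\partial y_{n+1}/\partial y_n,1)$ over the field of fractions of $A$. It satisfies $\eta \cdot \xi'\yy = 0$ for every $K$-derivation $\xi'$. Let $\Theta$ be a derivation of a subfield of $L((s))$ which contains all $\gamma_l(A)$, and assume that $\Theta$ restricts on $K$ to $\partial \in \{0,\partial_{ij}\}$. Then $\Theta\gamma_l - \gamma_l\partial$ is a $K$-derivation along $\gamma_l$. Applying it to $\yy$ and multiplying with $\gamma_l(\eta)$ we get
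\begin{equation} \label{sheet}
\Theta\tau_l = \gamma_l(\eta) \cdot \big(\Theta\gamma(\yy) - \gamma_l(\partial\yy)\big).
\end{equation}

Define
$$\Phi: (A \otimes_K V)^{n+1} \to \bigoplus_{l=2}^d L((s))/V, \qquad \mathbf a \otimes v \mapsto \Big(\frac{v\,\gamma_l(\eta \cdot \mathbf a)}{\tau_l}\Big)_l.$$
This map is linear over $A \otimes_K V$ if $A$ acts on the $l$-th summand through $\gamma_l$. Let $Q$ be its image, and let $\Sigma: Q \to L((s))/V$ be the sum of the components. If $\Theta\gamma(\yy) \in V^{n+1}$, then \eqref{sheet} says that
\begin{equation} \label{logarithmic}
(\Theta\tau_l/\tau_l)_l = \Phi\big(1 \otimes \Theta\gamma(\yy) - \partial\yy \otimes 1\big).
\end{equation}
We apply this formula three times.

First let $\Theta = \widetilde\partial_{ij}$, $i \ge 1$. The left side of \eqref{logarithmic} is zero. By \eqref{derivative}, $\Phi(z_j\ee_i \otimes 1)$ lies in the $V$-span of $\Phi(\ee_1),...,\Phi(\ee_{n+1})$. So this span is stable under $A$, and hence equals $Q$. Let $\mathfrak n$ be the kernel of $A \otimes_K V \to V$, $h \otimes v \mapsto \gamma(h)v$. It is generated by the elements $1 \otimes \gamma(z_j) - z_j \otimes 1$. Therefore $\mathfrak nQ$ is generated over $V$ by the elements
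$$q_{ij} = \Phi\big((1 \otimes \gamma(z_j) - z_j \otimes 1)\ee_i\big).$$

Next let $\Theta$ be the extension of $\gamma\partial_{ij}\gamma^{-1}$ to the field generated by the $\gamma_l(A)$, which is algebraic over $\gamma(A)$. Summing the components of \eqref{logarithmic} gives
$$\gamma(\partial_{ij}g/g) \equiv \Sigma(q_{ij}) \mod V.$$

Finally let $\Theta$ be the extension of $\gamma\xi\gamma^{-1}$. Since $\Phi(\xi\yy \otimes 1) = 0$, we obtain
$$\gamma(\xi g/g) \equiv \Sigma\Phi\big(1 \otimes \gamma(\xi\yy) - \xi\yy \otimes 1\big) \mod V.$$
The right side belongs to $\Sigma(\mathfrak nQ)$. Hence $\gamma(\xi g)$ lies in the ideal of $V$ generated by $\gamma(g)$ and the $\gamma(\partial_{ij}g)$.
\end{proof}

To exploit this property we need two known results on $\mathcal D$-modules. Let $Z$ be a smooth complex variety, $\Delta$ a reduced divisor on $Z$, and $\cM = \cO_Z(*\Delta)$ the sheaf of functions with arbitrary poles along $\Delta$. It carries the Hodge filtration $F_j\cM$. This is a good filtration with $F_{-1}\cM = 0$ and $\cO_Z \subseteq F_0\cM$. For $j \ge 0$, $F_j\cM = \cO_Z((j+1)\Delta)$ away from the singular locus of $\Delta$. The de Rham complex $\DR(\cM)$, starting in degree 0, is filtered by
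$$F_j\DR(\cM) = [F_j\cM \to \Omega_Z^1 \otimes F_{j+1}\cM \to \Omega_Z^2 \otimes F_{j+2}\cM \to \cdots].$$

\begin{Lemma} \label{Saito} {\rm \cite{Sa}, see also \cite{MuP}.}
Let $\mu: Y \to Z$ be a log resolution of $\Delta$ which is an isomorphism outside $\Delta$, and let $E = (\mu^*\Delta)_{\rm red}$. Then
$$\gr_{-i}\DR(\cM) \simeq R\mu_*\Omega_Y^i(\log E)[-i] \ \text{ for all } i.$$
In particular, $\gr_j\DR(\cM)$ is acyclic for $j > 0$ and $\gr_0\DR(\cM) \simeq \cO_Z$.
\end{Lemma}

The inclusion $\cO_Z \subseteq F_0\cM$ defines a map $\cO_Z \to \gr_0\DR(\cM)$, which is a quasi-isomorphism away from the singular locus of $\Delta$. This locus has codimension $\ge 2$. By Lemma \ref{Saito}, the map is therefore a quasi-isomorphism everywhere.

\begin{Lemma} \label{Ginsburg} {\rm \cite[Theorem 3.2]{Gi}}
If $\Delta$ is the zero set of a function $g$, then every covector in the characteristic variety of $\cM$ is a limit of covectors $\lambda\,(dg/g)(p)$ with $p \notin \Delta$ and $\lambda \to 0$.
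\end{Lemma}

Let $\Omega_K^\bullet$ be the de Rham complex of $K$ over $\CC$. For a line bundle $N$ on $X$, the $\partial_{ij}$ act on its pullback $N_K$ and define a complex $\Omega_K^\bullet \otimes_K N_K$ of sheaves on $X_K$. The sections of $N$ are cocycles of this complex.

\begin{Theorem} \label{injective}
For every line bundle $N$ on $X$ and every $q$, the natural map
$$H^q(X,N) \to \HH^q(U,\Omega_K^\bullet \otimes_K N_K)$$
is injective.
\end{Theorem}

\begin{proof}
Spread out $g$ to $Z = X \times T$, where $T$ is an open subset of the space of the $u_{ij}$. Let $\Delta$ be its zero set and $\cM = \cO_Z(*\Delta)$. By Proposition \ref{transversal} we may shrink $T$ such that, locally on $Z$, the two components of $dg$ satisfy
$$|d_Xg| \le C(|g|+|d_Tg|)$$
for a constant $C$. By Lemma \ref{Ginsburg}, a covector in the characteristic variety of $\cM$ is zero if its $T$-component is zero. Hence $\gr\cM$ is finitely generated over the polynomial ring over $\cO_Z$ in the symbols of the $\partial_{ij}$.

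Let $\DR_T = \Omega_T^\bullet \otimes \cM$ be the de Rham complex in the direction of $T$, filtered in the same way as $\DR(\cM)$. Then $\gr\DR_T$ is the Koszul complex of the above symbols on $\gr\cM$. Its cohomology is finitely generated and is annihilated by these symbols. So $\gr_j\DR_T$ is acyclic for $j \gg 0$.

The kernel of the projection $\gr_j\DR(\cM) \to \gr_j\DR_T$ has a finite filtration with the factors
$$\Omega_X^i \otimes \gr_{j+i}\DR_T[-i], \quad i \ge 1.$$
By Lemma \ref{Saito} and descending induction, $\gr_j\DR_T$ is acyclic for all $j > 0$, and the projection is a quasi-isomorphism for $j = 0$. So we have maps of complexes
$$\DR_T \overset{\simeq}\longleftarrow F_0\DR_T \longrightarrow \gr_0\DR_T \overset{\simeq}\longleftarrow \cO_Z.$$
All maps and differentials are $\cO_X$-linear, and the maps are compatible with the inclusions of $\cO_X$ in degree 0.

Now tensor with $N$ and pass to the generic point of $T$. Since $U \to X_K$ is an affine morphism, we obtain a map
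$$\HH^q(U,\Omega_K^\bullet \otimes_K N_K) \to H^q(X_K,N_K) = H^q(X,N) \otimes K.$$
Its composition with the map of the theorem is $\phi \mapsto \phi \otimes 1$, which is injective.
\end{proof}

\begin{Remark}
The model for Theorem \ref{injective} is a moving hyperplane $\{\sum u_jx_j = 0\}$ in $\PP^n$. There the generator of $H^n(\PP^n,\omega)$ corresponds to the classical Cauchy-Fantappi\`e kernel, which is an $n$-form in the parameters $u_j$.
\end{Remark}

\section{The regularity of $X$}

We now combine Theorems \ref{truncated} and \ref{injective}.

\begin{Proposition} \label{normal}
$R_k = H^0(X,\cO_X(k))$ for $k \ge d-c+(2n^2+4n+1)(a-2)$.
\end{Proposition}

\begin{proof}
Let $\phi$ be a linear functional on $H^0(X,\cO_X(k))$ which vanishes on $R_k$. By Serre duality, $\phi \in H^n(X,N)$ for $N = \omega_X(-k)$. By Theorem \ref{injective} it suffices to show that the image of $\phi$ in $\HH^n(U,\Omega_K^\bullet \otimes_K N_K)$ is zero.

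Each $\partial = \partial_{ij}$ defines an operator $\partial: \cF_b \to \cF_{b+1}$ for $b \ge 1$, by the usual formula for the inverse image of a $\mathcal D$-module. Namely, write the derivation $\partial \circ \pi^*$ locally as $\sum_l f_l\,\pi^* \circ \xi_l$, where $f_l \in \cO_{X_K}$ and the $\xi_l$ are $\CC$-derivations of $\cO_P$. For $f \in \cO_{X_K}$ and $h \in \cJ_b$ set
$$\partial(f \otimes h) = \partial f \otimes h + \sum_l ff_l \otimes \xi_lh.$$
By Lemma \ref{stable}, the right side is a section of $\cF_{b+1}$. These operators satisfy the Leibniz rule. They commute with each other and with the maps $\iota: \cF_b \to \cF_{b+1}$ and $\cF_b \to \cO_{X_K}$.

Let $(\cK^\bullet,\delta)$ be the Cousin complex of $N_K$ \cite[Chapters IV and V]{Ha}. It is a resolution of $N_K$ by injective $\cO_{X_K}$-modules, and it is functorial for maps of abelian sheaves. Hence the $\partial_{ij}$ act on it. Set
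$$C_b^{p,q} = \Omega_K^p \otimes_K \Hom(\cF_b,\cK^q).$$
The maps $\iota$ induce restriction maps $C_{b+1}^{p,q} \to C_b^{p,q}$. The rule $(\partial w)(h) = \partial(w(\iota h)) - w(\partial h)$ defines maps
$$\nabla: C_{b+1}^{p,q} \to C_b^{p+1,q} \quad (b \ge 1).$$
They commute with $\delta$ and with the restriction maps, and $\nabla^2 = 0$. By Serre duality,
\begin{equation} \label{duality}
H^q(C_b^{p,\bullet},\delta) = \Omega_K^p \otimes_K \Ext^q(\cF_b,N_K) = \Omega_K^p \otimes_K H^{n-q}(\cF_b(k))^*.
\end{equation}

Represent $\phi$ by a cocycle of the Cousin complex of $N$ on $X$, and let $\kappa \in \Gamma(X_K,\cK^n)$ be its pullback. Then $\nabla\kappa = 0$. Through the maps $\cF_b \to \cO_{X_K}$ we may regard $\kappa$ as an element of each $C_b^{0,n}$.

For $0 \le p \le n$ set $b_p = (n-p)(2n+2)$ and $b_p' = b_p+2n+1$. Then
$$b_0' = 2n^2+4n+1 \quad \text{and} \quad b_p' = b_{p-1}-1 \ \text{ for } p \ge 1.$$
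By the assumption on $k$, Theorem \ref{truncated} applies to every $b_p$. We construct elements $w_p \in C_{b_p}^{p,n-1-p}$, $0 \le p \le n$, such that
\begin{equation} \label{zigzag}
\delta w_0 = \kappa \ \text{ in } C_{b_0}^{0,n}, \qquad \delta w_p = \nabla w_{p-1} \ \text{ in } C_{b_p}^{p,n-p} \ \text{ for } p \ge 1.
\end{equation}

Under \eqref{duality}, the class of $\kappa$ is the composition of $\phi$ with $H^0(\cF_{b_0}(k)) \to H^0(\cO_{X_K}(k))$. It is zero by Theorem \ref{truncated}(1). Hence $w_0$ exists.

Let $p \ge 1$ and assume that $w_0,...,w_{p-1}$ have been found. Since $\nabla\kappa = 0$ and $\nabla^2 = 0$, the element $\nabla w_{p-1} \in C_{b_p'}^{p,n-p}$ is a cocycle for $\delta$. By \eqref{duality}, its class lies in $\Omega_K^p \otimes_K H^p(\cF_{b_p'}(k))^*$. By Theorem \ref{truncated}(2), the restriction of this class to $\Omega_K^p \otimes_K H^p(\cF_{b_p}(k))^*$ is zero. Hence $w_p$ exists. Note that $w_n = 0$ because $\cK^{-1} = 0$.

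By \eqref{trivial}, all these elements restrict to the double complex $\Omega_K^\bullet \otimes_K \Gamma(U,\cK^\bullet)$, which computes $\HH^\bullet(U,\Omega_K^\bullet \otimes_K N_K)$. By \eqref{zigzag}, $\kappa$ is there the total differential of $\sum_p \pm w_p$ for suitable signs. Thus the image of $\phi$ is zero.
\end{proof}

\begin{Theorem} \label{main1}
Let $\varepsilon$ be the intercept of the function $\reg J^t$, where $J$ is generated by $n+2$ generic linear forms in $R \otimes K$. Then
$$\reg X \le d-c+1 + (2n^2+4n+1)\max\{\varepsilon-2,0\}.$$
\end{Theorem}

\begin{proof}
By Kwak and Park \cite{KP}, the sheaf $\cO_X$ is $(d-c)$-regular. This means that $H_\mm^i(R)_j = 0$ for $i \ge 2$ and $i+j > d-c$. Moreover, $H_\mm^0(R) = 0$. By Proposition \ref{normal}, $H_\mm^1(R)_k = 0$ for $k \ge d-c+(2n^2+4n+1)(a-2)$. Since $\reg X = \reg R+1$ and $a-2 = \max\{\varepsilon-2,0\}$, the assertion follows.
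\end{proof}

\begin{Theorem} \label{main2}
Let $X$ be a smooth non-degenerate complex projective variety of dimension $n$, degree $d$ and codimension $c$. Then
$$\reg X \le d-c+1+2n^3.$$
\end{Theorem}

\begin{proof}
By Proposition \ref{intercept}, the error term of Theorem \ref{main1} vanishes for $n \le 2$. For $n \ge 3$ it is at most $(2n^2+4n+1)(n-2) = 2n^3-7n-2$.
\end{proof}

Theorem \ref{main2} bounds the whole defect sequence, in the sense of \cite{HNT}, of every equigenerated ideal of finite colength in $R$.

\begin{Corollary}
Let $Q \subset R$ be an ideal generated by forms of degree $m$ with $\dim R/Q = 0$. Then for all $t \ge 1$,
$$\reg Q^t - mt \le d-c+2n^3+n(m-1).$$
\end{Corollary}

\begin{proof}
By \cite[Proposition 1.2]{EH}, $\reg R/Q^t \le mt+\reg R+n(m-1)-1$. Moreover, $\reg Q^t \le \max\{\reg R, \reg R/Q^t+1\}$. Now apply Theorem \ref{main2}.
\end{proof}

\begin{Remark}
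The term $d-c+1$ cannot be improved, since it is attained by hypersurfaces and by varieties of minimal degree. The error term comes entirely from the forms of degree $a$ in Proposition \ref{factor}, each of which costs $a-2$. The conjecture of Eisenbud and Goto for smooth complex varieties would follow from the above proof if the conclusions of Theorem \ref{truncated} held for all $k \ge d-c$ and $b \le 2n(n+1)$. We do not know whether this is so.
\end{Remark}

\end{document}
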